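\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,textheight=9in,textwidth=6.5in,top=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[2]{\left\langle #1,#2\right\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Tight Sampling Bounds for Multistage Stochastic Convex Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how many conditional samples are needed to solve a convex
stochastic program with $H$ random stages. For Lipschitz costs, fixed $H$ and
unrestricted dimension, the answer is $\Theta(\epsilon^{-2H})$. Thus no
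algorithm improves on sampling a scenario tree, which confirms the
intractability thesis of Shapiro and Nemirovski in the sampling model. For
smooth costs the answer drops to $\tilde\Theta(\epsilon^{-(H+1)})$ and is
attained by a multilevel method. We also give matching bounds under strong
convexity, and show that multistage linear programs of polynomial size can
require $2^{\Omega(H)}$ samples for constant accuracy.
\end{abstract}

\section{Introduction}
We study convex stochastic programs in which a first decision is followed by
$H\ge1$ rounds of observation and recourse:
\begin{equation}\label{eq:main}
\min_{x_0\in\X_0}\Big\{F(x_0):=f_0(x_0)+\E\Big[\min_{x_1\in\X_1}f_1(x_0,x_1,\xi_1)
+\cdots+\E\Big[\min_{x_H\in\X_H}f_H(x_{H-1},x_H,\xi_H)\,\Big|\,\xi_{1:H-1}\Big]\cdots\Big]\Big\}.
\end{equation}
The compact convex sets $\X_t\subset\R^d$ and the convex costs $f_t$ are known.
The law of $\xi_1,\dots,\xi_H$ is available only through a simulator, which
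takes a history and extends it by one step:
\begin{equation}\label{eq:oracle}
\mathrm{Sim}(\xi_{1:t})\sim\mathrm{Law}(\xi_{t+1}\mid\xi_{1:t}),\qquad 0\le t<H.
\end{equation}

How many simulator calls does it take to find an $\epsilon$-suboptimal first
decision? For $H=1$ the answer is $\Theta(\epsilon^{-2})$ \cite{NY}. For larger
$H$, the standard method samples a scenario tree with about $\epsilon^{-2}$
children per node, at a total cost of about $\epsilon^{-2H}$ \cite{SN,Shapiro}.
Swamy and Shmoys \cite{SS} also use a tree whose size is exponential in $H$.
Dynamic stochastic approximation \cite{LZ} avoids storing the tree, but it still
takes $\epsilon^{-2H}$ samples, or $\epsilon^{-H}$ under strong convexity. On the
basis of the tree estimate, Shapiro and Nemirovski \cite{SN} argued in 2005 that
multistage programs are intractable in general.

That argument concerns one method, and there has been reason to doubt that it
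extends to all. Repeatedly nested expectations are just as expensive for a plain
tree, yet multilevel Monte Carlo computes them with roughly $\epsilon^{-2}$
samples at any fixed depth \cite{SW,SHK}. Other recent methods avoid the
exponential dependence on $H$ at the price of an exponential dependence on
$1/\epsilon$ \cite{CG,ZJ,CCGZ}. To our knowledge, no earlier lower bound for
arbitrary algorithms ruled out solving \eqref{eq:main} with
$\mathrm{poly}(H,1/\epsilon)$ samples.

We settle the question for Lipschitz and for smooth costs, with and without
strong convexity. We first give upper bounds (Sections \ref{sec:tree} and
\ref{sec:mlmc}). We then prove lower bounds for every randomized algorithm, with
no limit on its computation (Sections \ref{sec:lower} and \ref{sec:long}).
Table \ref{tab:main} collects the results.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.9}
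\begin{tabular}{|c|c|c|c|c|}
\cline{2-5}
\multicolumn{1}{c|}{}&\multicolumn{2}{c|}{$L$-Lipschitz}&\multicolumn{2}{c|}{$L$-Lipschitz and $\gamma$-smooth}\\\cline{2-5}
\multicolumn{1}{c|}{}&Convex, $\norm{x}\le B$&$\lambda$-strongly convex&Convex, $\norm{x}\le B$&$\lambda$-strongly convex\\\hline
Upper&$\big(\frac{H^2L^2B^2}{\epsilon^2}\big)^H$&$\big(\frac{HL^2}{\lambda\epsilon}\big)^H$
&$\frac{HL^2B^2}{\epsilon^2}\big(\frac{H^3\Lambda^2\gamma B^2}{\epsilon}\big)^{H-1}$
&$\frac{L^2}{\lambda\epsilon}\big(\frac{H^2\Lambda^2\gamma}{\lambda}\big)^{H-1}$\\\hline
Lower&$\big(\frac{L^2B^2}{H\epsilon^2}\big)^H$&$\big(\frac{L^2}{H^2\lambda\epsilon}\big)^H$
&$\frac{L^2B^2}{H\epsilon^2}\big(\frac{\gamma B^2}{H^2\epsilon}\big)^{H-1}$
&$\frac{L^2}{H^2\lambda\epsilon}\big(\frac{\gamma}{H^3\lambda}\big)^{H-1}$\\\hline
\end{tabular}
\caption{\small Simulator calls needed for accuracy $\epsilon$ in unrestricted
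dimension, omitting a universal constant per stage. The factor $\Lambda$ is
logarithmic in the parameters. The smooth columns assume $\gamma\le L^2/\epsilon$;
for larger $\gamma$, smoothness does not change the rate.}
\label{tab:main}
\end{table}

\paragraph{On the power of scenario trees}
For Lipschitz costs and any fixed $H$, our bounds agree up to a constant factor.
A regularized scenario tree is therefore optimal. Adaptive sampling and variance
reduction cannot lower the exponent $2H$, and neither can the ability to choose
which scenarios to inspect.

\paragraph{On the power of smoothness}
With smooth costs, only one stage costs a factor of $\epsilon^{-2}$, and each
further stage costs $\epsilon^{-1}$. With strong convexity as well, each further
stage costs only the condition number. Both rates improve on those of
\cite{Shapiro,LZ}, and both are optimal up to logarithms for fixed $H$.

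\paragraph{On the role of dimension}
The $\epsilon^{-2H}$ bound uses dimension $\tilde O(\epsilon^{-2})$, and a large
dimension is necessary. In dimension $d$, the cost of a stage is
$\min\{d,L^2B^2/\epsilon^2\}$, up to logarithms and powers of $H$ (Theorem
\ref{thm:lowdim} and Corollary \ref{cor:long}).

\paragraph{Prior Lower Bounds}
Reaiche \cite{Reaiche} proved that the sample average method itself needs
exponentially many scenarios. Zhang and Sun \cite{ZS} bounded the iteration count
of dual dynamic programming. Neither result covers other algorithms. The hardness
results of \cite{DS,HKW} concern computation with an explicitly given
distribution, and the \#P-hardness there already occurs at $H=1$, where sampling
is cheap. Kearns, Mansour and Ng \cite{KMN} gave an exponential lower bound for
planning in Markov decision processes by hiding a reward at the end of one action
sequence. That requires actions to steer the simulator. In \eqref{eq:main} they
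do not, so any single scenario has a negligible effect.

Our construction builds on the randomized lower bound of Woodworth and Srebro
\cite{WS} for finite sums, from which we take two ideas. The first is a chain of
penalties linking hidden, nearly orthogonal directions, with consecutive links
assigned to different functions so that exact access to one function does not
help. The second is to run $n$ problems on orthogonal subspaces, which multiplies
the work by $n$ but shrinks the gap by only $\sqrt n$. We put one link in each
stage and split into $n$ subspaces at \emph{every} link. The loss of $\sqrt n$ is
then paid once, while the gains in work multiply. To force the algorithm into
many subspaces, we tie them together by Shamir's secret sharing \cite{Shamir},
applied recursively as in \cite{BL}.

\paragraph{Notation and Definitions}
Norms are Euclidean unless marked otherwise. Each $\xi_t$ takes finitely many
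values, and none of our upper bounds depends on how many. Each
$f_t(\cdot,\cdot,\xi)$ is convex on $\R^{2d}$. A program is \emph{$L$-Lipschitz}
if all subgradients of its costs at feasible points have norm at most $L$, and
\emph{$\gamma$-smooth} if the costs have $\gamma$-Lipschitz gradients everywhere.
It is \emph{$B$-bounded} if every $\X_t$ lies in the ball of radius $B$ about the
origin, and \emph{$\lambda$-strongly convex} if $f_t-\frac\lambda2\norm{x_t}^2$
is convex for all $t<H$.

For a class of programs, $\N$ is the least worst-case expected number of calls to
\eqref{eq:oracle} among algorithms that always return $\hat x\in\X_0$ with
$\E F(\hat x)-\min F\le\epsilon$. We write $C$ for universal constants. The value
functions are given by $W_H=0$ and
\[
V_t(x,\xi_{1:t})=\min_{y\in\X_t}\{f_t(x,y,\xi_t)+W_t(y,\xi_{1:t})\},\qquad
W_{t-1}(x,\xi_{1:t-1})=\E[V_t(x,\xi_{1:t})\mid\xi_{1:t-1}],
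\]
so that $F=f_0+W_0$. They are convex in $x$. In an $L$-Lipschitz program they are
also $L$-Lipschitz, since $x$ enters $V_t$ only through $f_t$.

\section{Optimizing Lipschitz Programs}\label{sec:tree}
The tree method draws $N$ independent children at every node and solves the
resulting deterministic problem. Its usual analysis goes through uniform
convergence and loses a factor of $d$ per stage \cite{Shapiro}. We instead apply
the stability argument of \cite{SSSS} at each node. If the program is not
strongly convex, we first add $\frac\lambda2\norm{x_t}^2$ to each $f_t$ with
$t<H$, taking $\lambda=\epsilon/(HB^2)$. This gives the exponents of \cite{LZ} in
our setting, with explicit dependence on $H$ (see Appendix \ref{app:tree}).

\begin{theorem}\label{thm:tree}
For $L$-Lipschitz, $\lambda$-strongly convex programs and
$\epsilon\le L^2/\lambda$, we have $\N\le2\lceil2HL^2/(\lambda\epsilon)\rceil^H$.
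For $L$-Lipschitz, $B$-bounded programs and $\epsilon\le LB$, we have
$\N\le2\lceil4H^2L^2B^2/\epsilon^2\rceil^H$.
\end{theorem}

\section{Leveraging Smoothness and Low Dimension}\label{sec:mlmc}
A stage of the tree is expensive because every node solves its subproblem to full
accuracy. When the costs are smooth, most nodes can do much less. Running $2^j$
steps of stochastic gradient descent (SGD) on the problem that defines $V_t$
gives a gradient of $V_t$ with squared error proportional to
$2^{-j}\gamma/\lambda$. Choosing $j$ at random and reweighting makes this estimate
almost unbiased at logarithmic cost. This is randomized multilevel Monte Carlo
\cite{Giles,BG}. It was applied to minimizers in \cite{ACJJS} and recursively to
nested expectations in \cite{SW,SHK}. Applied at every stage, it gives the
following bound (see Appendix \ref{app:smooth}).

\begin{theorem}\label{thm:smooth}
For $L$-Lipschitz, $\gamma$-smooth, $\lambda$-strongly convex programs and
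$\epsilon\le L^2/\lambda$,
\[
\N\le\frac{CL^2}{\lambda\epsilon}\Big(\frac{CH^2\Lambda^2\gamma}{\lambda}\Big)^{H-1},
\qquad\Lambda=\log\frac{2H\gamma L^2}{\lambda^2\epsilon}.
\]
For $L$-Lipschitz, $\gamma$-smooth, $B$-bounded programs and
$\epsilon\le\min\{LB,\gamma B^2\}$, the same bound holds with
$\lambda=\epsilon/(HB^2)$.
\end{theorem}

In low dimension we can estimate entire value functions on a net in place of
their gradients. The computation is exponential in $d$, but few samples are
needed (see Appendix \ref{app:lowdim}).

\begin{theorem}\label{thm:lowdim}
For $L$-Lipschitz, $B$-bounded programs in dimension $d$ and $\epsilon\le LB$,
\[
\N\le\frac{L^2B^2}{\epsilon^2}\Big(CdH^2\log^3\frac{2HdLB}{\epsilon}\Big)^H.
\]
\end{theorem}

\section{Lower Bounds for Arbitrary Algorithms}\label{sec:lower}
We want programs in which the best first decision encodes a secret that no small
set of scenarios reveals. Splitting a secret into additive shares at each node
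would hide it, but the gap would then fall by a constant factor per stage. A
wrong guess must instead conflict with \emph{almost all} children of a node.
Polynomials of low degree provide both properties.

Fix integers $1\le n\le m$. Set $n_t=n$ for $t<H$ and $n_H=m$, and let
\[
c=\frac1{8H},\qquad k_t=\lceil cn_t\rceil,\qquad Q=k_1k_2\cdots k_H.
\]
Choose a prime $q$ with $\max\{m,8\}<q\le2\max\{m,8\}$. Let $\mathcal P_t$ be the
set of polynomials over $\F_q$ of degree less than $k_{t+1}$.

\paragraph{The distribution}
Consider the tree whose nodes at depth $t$ are the sequences
$\nu=(i_1,\dots,i_t)$ with $1\le i_r\le n_r$. A \emph{labeling} assigns a symbol
$s_\nu\in\F_q$ to every node and a polynomial $p_\nu\in\mathcal P_t$ to every node
of depth $t<H$, subject to
\begin{equation}\label{eq:label}
p_\nu(0)=s_\nu,\qquad p_\nu(i)=s_{\nu i}\quad(1\le i\le n_{t+1}).
\end{equation}
Each labeling defines a process. The indices $i_t$ are independent and uniform,
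$\xi_t=i_t$ for $t<H$, and $\xi_H=(i_H,s_{i_1\dots i_H})$. Only the last
observation carries information, and it shows the symbol at one leaf. We will see
that fewer than $Q$ leaves say nothing about the root symbol $s_\emptyset$.

\paragraph{The decisions}
Choose unit vectors $v_s\in\R^D$, $s\in\F_q$, with $|\inner{v_s}{v_{s'}}|\le c$
for $s\ne s'$. By Hoeffding's inequality and a union bound, normalized random
sign vectors have this property with positive probability when
$D=\lfloor256H^2\log q\rfloor+1$. Let $\X_H=\{0\}$. For $t<H$, let $\X_t$ be the
convex hull of the vectors
\begin{equation}\label{eq:u}
u(p)=\frac B{\sqrt2}\Big(v_{p(0)},\ \frac{v_{p(1)}}{\sqrt{n_{t+1}}},\ \dots,\
\frac{v_{p(n_{t+1})}}{\sqrt{n_{t+1}}}\Big),\qquad p\in\mathcal P_t,
\end{equation}
padded with zeros to dimension $d=(m+1)D$. These vectors have norm $B$. At each
stage, let $A_i$ be the linear map that extracts block $i$ and rescales it so
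that $A_iu(p)=v_{p(i)}$, for $0\le i\le n_{t+1}$. Block $0$ of a decision is a
guess for the symbol at the current node, and block $i$ is a guess for the symbol
at child $i$.

\subsection{Non-Smooth Costs}
Let $\rho=8\epsilon$ and $\psi(z)=\rho\norm z$. The costs are $f_0=0$ and
\begin{equation}\label{eq:costs}
f_t(x,y,i)=\psi(A_ix-A_0y)\quad(1\le t<H),\qquad
f_H(x,y,(i,s))=\rho\big(1-\inner{v_s}{A_ix}\big).
\end{equation}
Each link asks a child to adopt the guess that its parent made for it. The last
cost compares the guess with the truth. Playing $u(p_\nu)$ at every node costs
nothing.

A decision with the wrong symbol at $\nu$ uses a polynomial other than $p_\nu$,
so it is wrong at all but a $c$ fraction of the children. Each such child must
either pay for the link or pass the error on. Only an $O(1/H)$ fraction of the
error is lost per stage, so a wrong first decision costs $\Omega(\rho)$.

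The Lipschitz constant is $O(\rho\sqrt m/B)$ regardless of $H$, because each link
restores the amplitude that \eqref{eq:u} divided among the blocks. We can
therefore take $n=m\approx L^2B^2/\epsilon^2$ (proofs in Appendix
\ref{app:lower}).

\begin{theorem}\label{thm:lb1}
For $L$-Lipschitz, $B$-bounded programs and $\epsilon\le LB/16$,
\[
\N\ge\frac14\Big(\frac{L^2B^2}{4096\,H\epsilon^2}\Big)^H,
\]
already in dimension $O\big(\frac{H^2L^2B^2}{\epsilon^2}\log\frac{LB}\epsilon\big)$.
\end{theorem}

Shrinking the domain and adding a small quadratic term yields the strongly convex
case.

\begin{theorem}\label{thm:lb2}
For $L$-Lipschitz, $\lambda$-strongly convex programs and
$\epsilon\le L^2/(512H\lambda)$,
\[
\N\ge\frac14\Big(\frac{L^2}{8192\,H^2\lambda\epsilon}\Big)^H,
\]
already in dimension $O\big(\frac{HL^2}{\lambda\epsilon}\log\frac{L^2}{\lambda\epsilon}\big)$.
\end{theorem}

\subsection{Smooth Costs}
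Woodworth and Srebro \cite{WS} use Moreau envelopes to pass from Lipschitz to
smooth problems in their algorithms. Here the same device smooths the links:
\begin{equation}\label{eq:huber}
\psi(z)=\min_{z'}\Big\{\rho\norm{z'}+\frac\beta2\norm{z-z'}^2\Big\},\qquad\beta=6H\rho.
\end{equation}
Smoothness now limits $n$ to about $\gamma B^2/(H\epsilon)$. The last cost is
linear, so $m$ is unaffected.

\begin{theorem}\label{thm:lb3}
For $L$-Lipschitz, $\gamma$-smooth, $B$-bounded programs with
$\epsilon\le LB/16$ and $192H\epsilon/B^2\le\gamma\le L^2/\epsilon$,
\[
\N\ge\frac14\cdot\frac{L^2B^2}{4096\,H\epsilon^2}
\Big(\frac{\gamma B^2}{4096\,H^2\epsilon}\Big)^{H-1}.
\]
\end{theorem}

\begin{theorem}\label{thm:lb4}
For $L$-Lipschitz, $\gamma$-smooth, $\lambda$-strongly convex programs with
$\epsilon\le L^2/(512H\lambda)$ and $97H^2\lambda\le\gamma\le L^2/\epsilon$,
\[
\N\ge\frac14\cdot\frac{L^2}{8192\,H^2\lambda\epsilon}
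\Big(\frac{\gamma}{8192\,H^3\lambda}\Big)^{H-1}.
\]
\end{theorem}

The dimensions are those of Theorems \ref{thm:lb1} and \ref{thm:lb2},
respectively.

\paragraph{Remark:}
The proofs allow the algorithm to name any leaf it wishes to inspect. The bounds
also hold for estimating $\min F$ to within $\epsilon$ with probability $2/3$
(see the end of Appendix \ref{app:params}).

\section{Lower Bounds for Long Horizons and Linear Programs}\label{sec:long}
The construction need not use every stage, and it can be scaled to fit a given
dimension.

\begin{corollary}\label{cor:long}
Consider $L$-Lipschitz, $B$-bounded programs with $\epsilon\le LB/16$.
\begin{enumerate}
\item[(a)] If $H'=\min\{H,\lfloor L^2B^2/(8192\epsilon^2)\rfloor\}\ge1$, then
$\N\ge2^{H'}/4$.
\item[(b)] In dimension $d$, $\N\ge\frac14\big(\frac m{8H}\big)^H$ whenever
$m=\min\big\{\big\lfloor\frac{L^2B^2}{256\epsilon^2}\big\rfloor,
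\big\lfloor\frac d{514H^2\log(16d)}\big\rfloor\big\}\ge1$.
\end{enumerate}
\end{corollary}

By part (a), every method must be exponential in either $H$ or
$L^2B^2/\epsilon^2$. The sets $\X_t$ above can have very many vertices, but that
is not the source of the difficulty. If we use only polynomials of degree at most
one and turn the links into constraints, we obtain a small linear program (see
Appendix \ref{app:lp}).

\begin{theorem}\label{thm:lp}
For every $H\ge1$ there is a multistage linear program with at most $16H^2$
variables per stage, constraint coefficients in $\{0,\pm1\}$, relatively complete
recourse, and total cost in $[0,1]$, with the following property. Any algorithm
whose expected suboptimality is below $1/4$ for every law of $\xi$ makes, for some
law, more than $2^H/4$ simulator calls in expectation.
\end{theorem}

\section{Conclusion}
For every fixed number of stages, we have found the sample complexity of
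\eqref{eq:main} up to constants for Lipschitz costs and up to logarithms for
smooth costs. The exponential growth that Shapiro and Nemirovski observed for
scenario trees belongs to the problem itself. Smoothness, strong convexity and
low dimension reduce the cost of a stage, but exponentially many samples are
still needed in general.

Some gaps remain. Our upper and lower bounds differ by a power of $H$ per stage,
which matters when the horizon is comparable to a power of $1/\epsilon$. In low
dimension they also differ by one overall factor of at most $L^2B^2/\epsilon^2$.
Finally, our hard processes have a last observation that depends on the whole
history, and our hard decisions are vectors. The lower bounds therefore do not
cover stagewise independent noise or optimal stopping.

\appendix
\section{Upper bounds}
\subsection{Lipschitz costs}\label{app:tree}
We begin with the stability lemma of \cite{SSSS}, in the form we need.

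\begin{lemma}\label{lem:stab}
Let $\phi$ be continuous and $\lambda$-strongly convex on a compact convex set.
Let $g_1,\dots,g_N$ be i.i.d.\ convex $L$-Lipschitz functions on that set, with
mean $\bar g$. Let $\hat y$ minimize $\hat\Phi=\phi+\frac1N\sum_jg_j$, and put
$\delta=2L^2/(\lambda N)$. Then
\[
\E(\phi+\bar g)(\hat y)-\delta\ \le\ \E\min\hat\Phi\ \le\ \min(\phi+\bar g).
\]
\end{lemma}
\begin{proof}
For the second inequality, evaluate $\hat\Phi$ at the minimizer of
$\phi+\bar g$. For the first, replace $g_j$ by an independent copy $g_j'$ and call
the new minimizer $\hat y^j$. Strong convexity of the two objectives gives
\[
\lambda\norm{\hat y-\hat y^j}^2\le\tfrac1N\big[(g_j-g_j')(\hat y^j)-(g_j-g_j')(\hat y)\big]
\le\tfrac{2L}N\norm{\hat y-\hat y^j}.
\]
The point $\hat y^j$ has the law of $\hat y$ and is independent of $g_j$. Hence
$\E\bar g(\hat y)=\E g_j(\hat y^j)\le\E g_j(\hat y)+\delta$. Now average over $j$.
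\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Suppose first that the program is strongly convex. Let $\hat V_t(\cdot,\xi_{1:t})$
be the value function of a sampled subtree rooted at $\xi_{1:t}$, and let
$\bar V_t$ be its mean over that subtree. We claim that
\[
V_t-(H-t)\delta\le\bar V_t\le V_t\qquad(1\le t\le H).
\]
For $t=H$ this holds with equality. Suppose it holds at $t+1$. The functions
$\hat V_{t+1}$ at the $N$ children of a node are i.i.d., convex and
$L$-Lipschitz, and their mean $\bar g$ lies between $W_t-(H-t-1)\delta$ and $W_t$.
For each fixed $x$, Lemma \ref{lem:stab} with $\phi=f_t(x,\cdot,\xi_t)$ places
$\bar V_t(x)$ between $\min(\phi+\bar g)-\delta$ and $\min(\phi+\bar g)$. This
proves the claim.

At the root, the lemma with $\phi=f_0$ gives
\[
\E F(\hat x)\le\E(f_0+\bar g)(\hat x)+(H-1)\delta\le\min(f_0+\bar g)+H\delta\le\min F+H\delta.
\]
So $N=\lceil2HL^2/(\lambda\epsilon)\rceil\ge2$ suffices, and the tree takes
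$N+\dots+N^H\le2N^H$ calls.

In the bounded case, the regularizer with $\lambda=\epsilon/(HB^2)$ raises $F$ by
an amount in $[0,\epsilon/2]$. It does not change the Lipschitz constant of $f_t$
in $x_{t-1}$, which is the only one used above. Apply the first part with accuracy
$\epsilon/2$.
\end{proof}

\subsection{Smooth costs}\label{app:smooth}
Fix an integer $J\ge1$. The following standard estimator \cite{BG} works in any
finite-dimensional normed space.

\begin{lemma}\label{lem:mlmc}
Suppose $\norm{g^*}^2\le\Sigma$ and $\E\norm{G_j-g^*}^2\le2^{-j}\Sigma$ for
$0\le j\le J$. Independently of the $G_j$, draw $\ell$ with
$\Pr(\ell=j)=2^{-j}$ for $1\le j\le J$ and $\Pr(\ell=0)=2^{-J}$. Put
$g=G_0+2^\ell(G_\ell-G_{\ell-1})$ if $\ell\ge1$, and $g=G_0$ otherwise. Then
\[
\norm{\E g-g^*}^2\le2^{-J}\Sigma,\qquad\E\norm g^2\le20J\Sigma,\qquad\E2^\ell\le J+1.
\]
\end{lemma}
\begin{proof}
Telescoping gives $\E g=\E G_J$, and the first bound follows by Jensen's
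inequality. We have $\E\norm{G_0}^2\le4\Sigma$ and
$\E\norm{G_j-G_{j-1}}^2\le6\cdot2^{-j}\Sigma$, so
$\E\norm g^2\le8\Sigma+12J\Sigma$. Finally, $\E2^\ell=J+2^{-J}$.
\end{proof}

A \emph{$\sigma$-estimator} for $W_t$ is a procedure that, given a history and
$y\in\X_t$, returns $g$ such that $\E\norm g^2\le\sigma^2$ and $\E g$ is within
$2^{-J/2}\sigma$ of a subgradient of $W_t$ at $y$. We adapt the analysis of
\cite{LSB} to this small bias.

\begin{lemma}\label{lem:sgd}
Let $\Phi=\phi+W_t$ on $\X_t$, where $\phi$ is $\lambda$-strongly convex and
$\norm{\nabla\phi}\le\sigma$. Run projected SGD on $\Phi$ using $\nabla\phi$, a
$\sigma$-estimator for $W_t$, and step sizes $\eta_k=4/(\lambda(k+1))$. For
$N\le2^J$, the average $\bar y_N=\frac2{N(N+1)}\sum_{k=1}^Nky_k$ satisfies
$\E\Phi(\bar y_N)-\min\Phi\le17\sigma^2/(\lambda N)$.
\end{lemma}
\begin{proof}
Let $y^*$ be the minimizer, $r_k=\E\norm{y_k-y^*}^2$ and $b=2^{-J/2}\sigma$. The
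step direction has second moment at most $4\sigma^2$. The inner product of its
conditional mean with $y_k-y^*$ is at least
\[
\Phi(y_k)-\Phi(y^*)+\tfrac\lambda2\norm{y_k-y^*}^2-b\norm{y_k-y^*}
\ge\Phi(y_k)-\Phi(y^*)+\tfrac\lambda4\norm{y_k-y^*}^2-\tfrac{b^2}\lambda.
\]
Expanding $r_{k+1}$ and using that projection is non-expansive, we get
\[
\E\Phi(y_k)-\Phi(y^*)\le\frac{b^2}\lambda+\frac{8\sigma^2}{\lambda(k+1)}
+\frac\lambda8\big[(k-1)r_k-(k+1)r_{k+1}\big].
\]
Multiply by $k$ and sum, so that the last terms telescope. By convexity, the
suboptimality of $\bar y_N$ is at most $b^2/\lambda+16\sigma^2/(\lambda(N+1))$ in
expectation. It remains to note that $b^2\le\sigma^2/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\kappa=\gamma/\lambda\ge1$. Fix $x$ and $\xi_{1:t}$, write
$\phi=f_t(x,\cdot,\xi_t)$ and $\Phi=\phi+W_t$, and let $y^*$ minimize $\Phi$.
Optimality means that
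\begin{equation}\label{eq:opt}
\inner{\nabla\phi(y^*)}{y-y^*}+W_t(y)-W_t(y^*)\ge0\qquad\text{for all }y\in\X_t.
\end{equation}
Together with joint convexity of $f_t$, this shows that
$g^*=\nabla_xf_t(x,y^*,\xi_t)$ is a subgradient of $V_t$ at $x$.

A convex $\gamma$-smooth function $f$ satisfies
$\norm{\nabla f(z)-\nabla f(z')}^2\le2\gamma[f(z)-f(z')-\inner{\nabla f(z')}{z-z'}]$
\cite[Theorem 2.1.5]{Nesterov}. Apply this to $z=(x,y)$ and $z'=(x,y^*)$, and use
\eqref{eq:opt}:
\begin{equation}\label{eq:coco}
\norm{\nabla_xf_t(x,y,\xi_t)-g^*}^2\le2\gamma\big[\Phi(y)-\Phi(y^*)\big].
\end{equation}

We now build estimators backwards in time. For $W_{H-1}$, sample $\xi_H$, solve
the last stage exactly and return $g^*$. This is an $L$-estimator that uses one
call.

Suppose we have a $\sigma$-estimator for $W_t$, with $\sigma\ge L$ and
$1\le t<H$. To estimate a subgradient of $W_{t-1}$ at $x$, sample $\xi_t$ and
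$\ell$, and run $2^\ell$ steps of SGD on $\Phi$. Return the vector $g$ of Lemma
\ref{lem:mlmc} with $G_j=\nabla_xf_t(x,\bar y_{2^j},\xi_t)$. By Lemma
\ref{lem:sgd} and \eqref{eq:coco}, the hypotheses of Lemma \ref{lem:mlmc} hold
conditionally on $\xi_t$, with $\Sigma=34\kappa\sigma^2$. The mean of $g^*$ over
$\xi_t$ is a subgradient of $W_{t-1}$. We have thus built a $\sigma'$-estimator
with $\sigma'^2=680J\kappa\sigma^2$, and the bound on the expected number of calls
has grown by a factor of at most $J+2$.

We end with a $\sigma_0$-estimator for $W_0$, where
$\sigma_0^2=L^2(680J\kappa)^{H-1}$, which uses at most $(J+2)^{H-1}$ calls in
expectation. Take the least $J\ge1$ such that
$2^J\ge17\sigma_0^2/(\lambda\epsilon)$. By Lemma \ref{lem:sgd}, $2^J$ steps of SGD
on $F$ reach accuracy $\epsilon$. Minimality gives
$2^J\le34\sigma_0^2/(\lambda\epsilon)$, and hence $J=O(H\Lambda)$. The expected
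number of calls is at most
\[
\frac{34L^2}{\lambda\epsilon}\big(680J(J+2)\kappa\big)^{H-1}.
\]
In the bounded case, regularize as in Appendix \ref{app:tree} and ask for accuracy
$\epsilon/2$. This at most doubles $L$ and $\gamma$.
\end{proof}

\subsection{Low dimension}\label{app:lowdim}
We use Nemirovski's inequality \cite{DGVW}: for independent mean-zero vectors
$Y_j\in\R^M$ with $M\ge3$,
\[
\E\Big\|\sum_jY_j\Big\|_\infty^2\le2e\log M\sum_j\E\norm{Y_j}_\infty^2.
\]

\begin{proof}[Proof of Theorem \ref{thm:lowdim}]
Restrict each decision to an $\epsilon/(8HL)$-net of $\X_t$, of size at most
$M=\lceil1+16HLB/\epsilon\rceil^d$. This can only increase $F$. Rounding an optimal
policy shows that it increases $\min F$ by at most $\epsilon/2$. Next, subtract
from each $f_t(\cdot,\cdot,\xi)$ its value at a fixed feasible pair, which shifts
$F$ by a constant. The value functions of the restricted program are then vectors
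in $\R^M$ with sup norm at most $3HLB$.

In this proof, a $\sigma$-estimator for $W_t$ returns a vector $Z$ with
$\E\norm Z_\infty^2\le\sigma^2$ and $\norm{\E Z-W_t}_\infty^2\le2^{-J}\sigma^2$.
The average $\bar Z_N$ of $N\le2^J$ independent copies satisfies
\[
\E\norm{\bar Z_N-W_t}_\infty^2\le(16e\log M+2)\,\sigma^2/N\le K\sigma^2/N,\qquad K=46\log M.
\]
One sample of $V_H$ is a $3HLB$-estimator for $W_{H-1}$. Given a
$\sigma$-estimator for $W_t$ with $\sigma\ge3HLB$, sample $\xi_t$ and set
\[
G_j(x)=\min_y\{f_t(x,y,\xi_t)+\bar Z_{2^j}(y)\}.
\]
Minimization is non-expansive in the sup norm, so Lemma \ref{lem:mlmc} applies
with $g^*=V_t$ and $\Sigma=K\sigma^2$. It yields an estimator for $W_{t-1}$ with
$\sigma'^2=20JK\sigma^2$, at $J+2$ times the cost.

At the root we have $\sigma_0^2=9H^2L^2B^2(20JK)^{H-1}$. Minimizing
$f_0+\bar Z_{2^J}$ incurs expected error at most $2\sqrt{K\sigma_0^2\,2^{-J}}$.
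Take the least $J\ge1$ with $2^J\ge16K\sigma_0^2/\epsilon^2$, which makes this
error at most $\epsilon/2$. Then $J=O(H\log(2HdLB/\epsilon))$, and the expected
number of calls is at most $32K\sigma_0^2(J+2)^{H-1}/\epsilon^2$. Substituting $K$
and $\sigma_0$ gives the theorem.
\end{proof}

\section{Lower bounds}\label{app:lower}
\subsection{Few scenarios reveal nothing}
The labelings that satisfy \eqref{eq:label} form a vector space over $\F_q$.
Throughout this appendix, the labeling is drawn uniformly from that space. The
next lemma holds for any parameters with $1\le k_t\le n_t<q$.

\begin{lemma}\label{lem:secret}
Suppose an algorithm makes at most $Q/4$ calls in expectation for every labeling.
Let $\mathcal E$ be the event that it stops after fewer than $Q$ calls. Then
$\Pr(\mathcal E)\ge3/4$. Conditionally on $\mathcal E$, the symbol $s_\emptyset$ is
uniform and independent of the output.
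\end{lemma}
\begin{proof}
The probability bound is Markov's inequality. For the second assertion, we first
show that for any set $S$ of fewer than $Q$ leaves, some labeling has
$s_\emptyset=1$ and vanishes on $S$.

Put $Q_t=k_{t+1}\cdots k_H$, with $Q_H=1$. We prove by backward induction on $t$
that a subtree rooted at depth $t$ with fewer than $Q_t$ leaves in $S$ has a
labeling that equals $1$ at its root and vanishes on $S$. For $t=H$, the subtree
is a single leaf outside $S$, and we label it $1$.

For $t<H$, call a child \emph{heavy} if its subtree contains at least $Q_{t+1}$
leaves of $S$. There are at most $k_{t+1}-1$ heavy children, so the polynomial
\[
p(z)=\prod_{i\text{ heavy}}(1-z/i)
\]
belongs to $\mathcal P_t$. It has $p(0)=1$ and vanishes at the heavy children.
Assign $p$ to the root and label the heavy subtrees with zeros. Label the subtree
of each other child $i$ with $p(i)$ times the labeling given by induction. This
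completes the induction.

Adding a multiple of the resulting labeling is a bijection on labelings that
preserves the symbols on $S$ and shifts $s_\emptyset$ by any desired amount. So
$s_\emptyset$ is uniform and independent of the symbols on $S$.

Finally, fix the algorithm's coins and the random indices drawn by the simulator.
The algorithm becomes a decision tree that reads at most one leaf symbol per call.
Following a given path with fewer than $Q$ calls is the event that the symbols on
one fixed set of fewer than $Q$ leaves take given values. That event is
independent of $s_\emptyset$. Averaging over the fixed randomness proves the
lemma.
\end{proof}

\subsection{A wrong guess is costly}
Both choices of $\psi$ are convex, nonnegative and $\rho$-Lipschitz, and both
vanish at $0$. Both also satisfy
\begin{equation}\label{eq:zeta}
\psi(z)\ge\rho\norm z-\zeta,\qquad\zeta=\frac{\rho^2}{2\beta}=\frac\rho{12H}.
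\end{equation}
Since $\norm{A_ix}\le1$ at feasible points, all costs in \eqref{eq:costs} are
nonnegative. The policy that plays $u(p_\nu)$ at each node $\nu$ costs zero, so
$\min F=0$.

For a node $\nu$ at depth $t<H$ and $x\in\X_t$, we measure the error of the guess
by
\[
w_\nu(x)=1-\inner{v_{s_\nu}}{A_0x}\ge0.
\]

\begin{lemma}\label{lem:chain}
For every labeling and every $x\in\X_0$,
$F(x)\ge\frac58\rho\,w_\emptyset(x)-\frac\rho{12}$.
\end{lemma}
\begin{proof}
Let $\theta=1-3c$. We first show that, for $\nu$ at depth $t<H$ and $x\in\X_t$,
\begin{equation}\label{eq:step}
\frac1{n_{t+1}}\sum_{i=1}^{n_{t+1}}\big(1-\inner{v_{s_{\nu i}}}{A_ix}\big)\ge\theta\,w_\nu(x).
\end{equation}
Both sides are affine in $x$, so it suffices to take $x=u(p)$. If $p(0)=s_\nu$,
the right side is zero and the left side is nonnegative. Otherwise $p\ne p_\nu$,
and the two polynomials agree on at most $k_{t+1}-1\le cn_{t+1}$ points. Each of
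the remaining terms is at least $1-c$, so the left side is at least $(1-c)^2$.
Also $w_\nu(x)\le1+c$, and $(1-c)^2\ge(1-3c)(1+c)$. This proves \eqref{eq:step}.

We now show by backward induction that
\begin{equation}\label{eq:W}
W_t(x,\nu)\ge\rho\,\theta^{H-t}w_\nu(x)-(H-t-1)\zeta.
\end{equation}
For $t=H-1$, this is \eqref{eq:step}. For smaller $t$, any child $i$ and any
$y\in\X_{t+1}$, the inductive hypothesis and \eqref{eq:zeta} give
\begin{align*}
\psi(A_ix-A_0y)+W_{t+1}(y,\nu i)
&\ge\rho\,\theta^{H-t-1}\big(\norm{A_ix-A_0y}+1-\inner{v_{s_{\nu i}}}{A_0y}\big)-(H-t-1)\zeta\\
&\ge\rho\,\theta^{H-t-1}\big(1-\inner{v_{s_{\nu i}}}{A_ix}\big)-(H-t-1)\zeta.
\end{align*}
Minimizing over $y$, averaging over $i$ and applying \eqref{eq:step} yields
\eqref{eq:W}. To finish, take $t=0$ and use $\theta^H\ge1-3cH=5/8$.
\end{proof}

\begin{proposition}\label{prop:hard}
The programs \eqref{eq:costs} are $B$-bounded and $(16\epsilon\sqrt m/B)$-Lipschitz,
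and have dimension at most $514\,mH^2\log(16m)$. With the choice
\eqref{eq:huber}, they are also $(192Hn\epsilon/B^2)$-smooth. Any algorithm that
always makes at most $Q/4$ calls in expectation has $\E F(\hat x)>2\epsilon$ for
some labeling. Moreover, $Q\ge\frac m{8H}\big(\frac n{8H}\big)^{H-1}$.
\end{proposition}
\begin{proof}
At stage $t$, the map $(x,y)\mapsto A_ix-A_0y$ has operator norm at most
$\sqrt{2n_t+2}/B\le2\sqrt{n_t}/B$. The function $\psi$ is $\rho$-Lipschitz, and its
version \eqref{eq:huber} is $\beta$-smooth. The last cost is affine, with gradient
of norm $\rho\sqrt{2m}/B$. Substituting $\rho=8\epsilon$ and $\beta=48H\epsilon$
gives the stated constants. The dimension bound follows from $d=(m+1)D$ and
$q\le16m$, and the bound on $Q$ from its definition.

Every $x\in\X_0$ satisfies
$\frac1q\sum_s\inner{v_s}{A_0x}\le\frac1q+c\le\frac14$, as one checks at the
points $u(p)$. Since $w_\emptyset\ge0$, Lemma \ref{lem:secret} gives
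$\E w_\emptyset(\hat x)\ge\frac34\Pr(\mathcal E)\ge\frac9{16}$. By Lemma
\ref{lem:chain},
\[
\E F(\hat x)\ge\Big(\frac{45}{128}-\frac1{12}\Big)\rho>\frac\rho4=2\epsilon.
\]
This is an average over labelings, so it holds for at least one of them.
\end{proof}

\subsection{Choice of parameters}\label{app:params}
We use repeatedly that $\lfloor a\rfloor\ge a/2$ for $a\ge1$.

\begin{proof}[Proof of Theorems \ref{thm:lb1} and \ref{thm:lb3}]
Take $m=\lfloor L^2B^2/(256\epsilon^2)\rfloor\ge L^2B^2/(512\epsilon^2)$, which
makes the programs $L$-Lipschitz. For Theorem \ref{thm:lb1}, take $n=m$. For
Theorem \ref{thm:lb3}, use \eqref{eq:huber} and take
$n=\min\{m,\lfloor\gamma B^2/(192H\epsilon)\rfloor\}$. The programs are then
$\gamma$-smooth, and $\gamma\le L^2/\epsilon$ gives
$n\ge\gamma B^2/(512H\epsilon)$. In both cases, apply Proposition
\ref{prop:hard}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:lb2} and \ref{thm:lb4}]
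Set $B^2=2\epsilon/(H\lambda)$ and add $\frac\lambda2\norm{x_t}^2$ to $f_t$ for
every $t<H$. This raises $F$ by an amount in $[0,\epsilon]$. Hence
$\E F(\hat x)>2\epsilon$ in the original program implies expected suboptimality
above $\epsilon$ in the new one.

Take $m=\lfloor L^2/(512H\lambda\epsilon)\rfloor\ge L^2/(1024H\lambda\epsilon)$.
Then $16\epsilon\sqrt m/B\le L/2$ and $\lambda B\le L/2$, so the new programs are
$L$-Lipschitz. For Theorem \ref{thm:lb2}, take $n=m$.

For Theorem \ref{thm:lb4}, use \eqref{eq:huber}. The smoothness constant is at
most $96H^2n\lambda+\lambda\le97H^2n\lambda$, so we take
$n=\min\{m,\lfloor\gamma/(97H^2\lambda)\rfloor\}$. Since $\gamma\le L^2/\epsilon$,
this is at least $\gamma/(1024H^2\lambda)$. Proposition \ref{prop:hard} completes
both proofs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:long}]
For (a), apply Theorem \ref{thm:lb1} with horizon $H'$, and append stages that
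have zero cost and constant observations. For (b), apply Proposition
\ref{prop:hard} with $n=m$, and pad the decisions with zeros.
\end{proof}

\paragraph{Remark:}
To obtain the same bounds for estimating $\min F$, restrict $\X_0$ to the convex
hull of those $u(p)$ with $p(0)=0$. If $s_\emptyset=0$, the optimal value is $0$,
or at most $\epsilon$ after regularization. If $s_\emptyset=1$, then
$w_\emptyset\ge1-c\ge7/8$ on $\X_0$, and Lemma \ref{lem:chain} gives
$\min F>3\epsilon$. An estimate that is within $\epsilon$ with probability $2/3$
therefore has laws at total variation distance at least $1/3$ in the two cases.
By Lemma \ref{lem:secret}, an algorithm that makes at most $Q/4$ calls in
expectation achieves distance at most $1/4$.

\subsection{Linear programs}\label{app:lp}
\begin{proof}[Proof of Theorem \ref{thm:lp}]
Use the process of Section \ref{sec:lower} with $n_t=2H$, $k_t=2$ and a prime
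$2H<q\le4H$, so that $Q=2^H$. For $t<H$, the decision $\alpha_t$ is a probability
vector indexed by the $q^2$ polynomials of degree at most one. For $1\le t<H$,
impose the constraints
\[
\sum_{p:\,p(0)=s}\alpha_t(p)=\sum_{p:\,p(i_t)=s}\alpha_{t-1}(p)\qquad\text{for all }s\in\F_q.
\]
They can always be met using constant polynomials. The only cost is paid at the
end: after observing $(i_H,s)$, it is $\sum_{p:\,p(i_H)\ne s}\alpha_{H-1}(p)$,
which lies in $[0,1]$. Putting all mass on $p_\nu$ at each node is feasible and
costs zero.

Let $w_\nu$ be the mass that a feasible policy puts, at node $\nu$, on polynomials
with $p(0)\ne s_\nu$. At a leaf, let $w_\nu$ be the cost paid there. A polynomial
with $p(0)\ne s_\nu$ agrees with $p_\nu$ on at most one of the $2H$ children.
The constraints therefore give
\[
\frac1{2H}\sum_{i=1}^{2H}w_{\nu i}\ge\Big(1-\frac1{2H}\Big)w_\nu.
\]
Iterating, the expected cost of any feasible policy is at least
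$(1-\frac1{2H})^Hw_\emptyset\ge w_\emptyset/2$.

If an algorithm always makes at most $2^H/4$ calls in expectation, Lemma
\ref{lem:secret} gives $\E w_\emptyset\ge\frac34(1-\frac1q)\ge\frac12$. Its expected
suboptimality is then at least $1/4$ for some labeling.
\end{proof}

\end{document}
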